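\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amscd,amssymb}
\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\BB{\mathcal{B}}
\def\CC{\mathcal{C}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\PP{\mathcal{P}}
\def\RR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\UU{\mathcal{U}}
\def\WW{\mathcal{W}}
\def\XX{\mathcal{X}}
\def\bZ{\mathbf{Z}}
\def\bS{\mathbb{S}}
\def\Gm{\mathbb{G}_m}
\def\sym{\mathrm{Sym}}
\def\ext{{\textstyle\bigwedge}}
\def\Spin{\mathrm{Spin}}
\def\SO{\mathrm{SO}}
\def\OO{\mathrm{O}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\End{\mathrm{End}}
\def\Spec{\mathrm{Spec}\,}
\def\Res{\mathrm{Res}}
\def\PF{\mathrm{PF}}
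\def\Cl{\mathrm{Cl}}
\def\wt{\mathrm{wt}\,}
\def\ev{\mathrm{ev}}
\def\lra{\longrightarrow}
\def\ra{\rightarrow}
\def\map#1{\stackrel{#1}{\lra}}

\title{A duality for Spin Verlinde spaces of all levels\\
in every characteristic different from two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $C$ be any smooth projective curve over an algebraically closed field of
characteristic different from $2$. We prove that the Pfaffian of the tensor
product is a perfect pairing between level $k$ theta functions for orthogonal
bundles of rank $n$ and level $n$ theta functions for orthogonal bundles of
rank $k$, unless $n=k=1$, and that the higher cohomology vanishes. The
Verlinde formula for $\Spin_n$ in odd characteristic follows. For $k=2$ over
the complex numbers the duality is that of Pauly and Ramanan.
\end{abstract}

\section{Introduction}

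The Jacobian and the Prym varieties of a smooth projective curve $C$ may be
viewed together as the moduli of rank $2$ bundles with a quadratic form taking
values in the canonical bundle $\omega$. Using maps constructed by Oxbury
\cite{O}, Pauly and Ramanan \cite{PR} showed for complex curves that theta
functions of order $n$ on these abelian varieties are dual to sections of
$\PP^2$, where $\PP$ is the Pfaffian line bundle on the moduli of
$\Spin_n$-bundles. They asked whether this is part of a rank-level duality, as
the reciprocity laws of \cite{OW} suggest.

Over $\mathbb{C}$, rank-level dualities were proved for vector bundles by
Belkale \cite{Be1} and Marian--Oprea \cite{MO}, and for symplectic bundles by
Abe \cite{A} and Belkale \cite{Be2}. For orthogonal groups there are results in
levels $1$ and $2$ \cite{PR}, \cite{B}, \cite{Be2} and for odd ranks in genus
$0$ \cite{Mu}, and a general duality is predicted in physics \cite{ABHS}.
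Mukhopadhyay and Wentworth \cite{MW} prove an equality of dimensions for odd
ranks, but state that the duality map is not always an isomorphism. Our theorem
disagrees with this last statement; see section 8. These works rest on the
Verlinde formula or on conformal blocks and their flat connection, which are
tools of characteristic zero.

In this paper we remove both the restriction on the level and the restriction
to characteristic zero. Let $C$ be a smooth connected projective curve of genus
$g$ over an algebraically closed field $K$ with $\mathrm{char}\,K\neq 2$. Let
$\MM(\OO_n)$ be the stack of orthogonal bundles of rank $n$, and $\NN(\OO_k)$
the stack of $\omega$-orthogonal bundles of rank $k$, i.e., bundles with a
non-degenerate $\omega$-valued quadratic form. In rank $2$ we discard the
components formed by sums of two isotropic line bundles of different degrees,
which are all unstable. If $E$ is orthogonal and $F$ is $\omega$-orthogonal,
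then $E\otimes F$ has a Pfaffian line $\PF(E\otimes F)$ with a canonical
element $\theta(E\otimes F)$. On a product of connected components this line
bundle has the form $L\boxtimes L'$.

\begin{thm}\label{main}
Let $n,k\geq 1$ with $(n,k)\neq(1,1)$. For any curve $C$ as above and any
connected components $\BB\subset\MM(\OO_n)$ and $\BB'\subset\NN(\OO_k)$, the
section $\theta$ induces an isomorphism of finite-dimensional spaces
$$ H^0(\BB',L')^\vee \map{\sim} H^0(\BB,L). $$
Moreover $H^i(\BB,L)=H^i(\BB',L')=0$ for $i>0$.
\end{thm}

Let $\MM^+(\Spin_n)$ and $\MM^-(\Spin_n)$ be the stacks of special Clifford
bundles with spinor norm $\cO$ and $\cO(p)$ respectively, $p\in C$. They lie
over the two components $\BB^\pm\subset\MM(\OO_n)$ with trivial determinant.
Let $L'_\pm$ be the corresponding line bundles on $\NN(\OO_k)$.

\begin{thm}\label{spin}
For $n\geq 3$ and $k\geq 2$, the section $\theta$ induces isomorphisms,
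canonical up to a scalar on each summand,
$$ \bigoplus_{\BB'\in\pi_0\NN(\OO_k)} H^0(\BB',L'_\pm)^\vee \map{\sim}
H^0(\MM^\pm(\Spin_n),\PP^k). $$
The higher cohomology of $\PP^k$ vanishes, and the dimension of these spaces is
the same as in characteristic zero, that is, the Verlinde number.
\end{thm}

For $k=2$ the components $\BB'$ are the quotients of $\mathrm{Pic}^{g-1}(C)$
and of the Prym varieties $P_\eta^{ev}$, $P_\eta^{odd}$ by their involutions,
up to automorphism groups. So for $k=2$ and $K=\mathbb{C}$ we get theorem 1.1
of \cite{PR}, stated on moduli stacks.

By symmetry, the duality amounts to showing that every $t\in H^0(\BB,L)$ is a
linear combination of the sections $\theta_F=\theta(\,\cdot\otimes F)$. We do
this directly on the given curve, with no degeneration and no knowledge of the
dimension. First we extend $t$ to bundles with a degenerate quadratic form
(proposition \ref{extension}), so that $t$ becomes a section of a polynomial
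functor of the underlying vector bundle. Next we recover $t$ as a trace over a
Quot scheme (proposition \ref{trace}). Finally we show that the kernel of this
trace formula is a function on a space of $\omega$-orthogonal bundles $F$, with
value $\theta_F$ at $F$ (proposition \ref{kernel}).

The idea of exchanging rank and level through sub and quotient bundles is due
to \cite{Be1} and \cite{MO}. The weight argument of section 4 is the method of
Teleman \cite{T}, see also \cite{HL}. The description of Pfaffians by Clifford
algebras is taken from \cite{BD}.

\section{Notation and preliminaries}

For a family of sheaves on $C$, the symbols $H^i$ and $R\Gamma$ denote direct
images to the parameter space. Symmetric and exterior powers of complexes are
derived powers \cite{DP}, \cite{I}, and $\Gamma(\cdot)=\bigoplus\Gamma^j(\cdot)$
denotes divided powers. We fix a point $x\in C$ and a theta-characteristic
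$\kappa$. Tensoring by $\kappa$ identifies $\MM(\OO_n)$ with $\NN(\OO_n)$.
These stacks are smooth.

\subsection{Pfaffian line bundles}\label{pfaffian}

We recall some facts from \cite{M}, \cite{LS} section 7 and \cite{BD} section
4. Let $A,B$ be Lagrangian subbundles of a non-degenerate quadratic bundle $M$.
Then
$$\Cl(M)/\big(A\cdot\Cl(M)+\Cl(M)\cdot B\big)$$
is a line bundle, and the square of the class of $1$ is the determinant of
$A\oplus B\ra M$. For a family $G$ of $\omega$-orthogonal bundles and a large
multiple $D$ of $x$, take $M=G(D)/G(-D)$ with the residue form, $A=H^0(G(D))$
and $B=G/G(-D)$. This defines $\PF(G)$ and $\theta(G)$, which are square roots
of $\det R\Gamma(G)^{-1}$ and of its canonical section.

The \emph{parity} $h^0(G)\bmod 2$ is locally constant. For an isotropic
subbundle $I\subset G$ we have
\begin{equation}\label{reduction}
\PF(G)\cong\det R\Gamma(I)^{-1}\otimes\PF(I^\perp/I),\qquad
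h^0(G)\equiv\chi(I)+h^0(I^\perp/I).
\end{equation}
If $G$ and $G'$ coincide generically, then
$\PF(G')\cong\PF(G)\otimes\det H^0(G/G\cap G')$, and the parities differ by the
length of $G/G\cap G'$.

\subsection{Connected components}

Let $\BB$ be a component of $\MM(\OO_n)$. It carries the line bundles
$L_F=\PF(E\otimes F)$ and $\lambda=\det E_x$, and $\lambda^2$ is trivial.

\begin{lem}\label{components}
\begin{enumerate}
\item The components of $\NN(\OO_k)$ are distinguished by determinant and
parity.
\item Regular functions on any large enough quasi-compact open substack of
$\BB$ are constant.
\item For $F$ of given rank and determinant, $L_F$ depends only on the parity
of $F$, and a change of parity tensors it by $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
An isotropic line in a fibre of $F$ defines an elementary modification $F'$,
with $F/F\cap F'$ of length $1$. By Tsen's theorem, quadratic forms over $K(C)$
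are classified by rank and discriminant. So two bundles with the same rank and
determinant are generically isometric, and by the Cartan decomposition they are
joined by a chain of elementary modifications. This gives 3.

If $k\geq3$, or if $k=2$ and $F$ is not a sum of isotropic line bundles, the
variety of isotropic lines in the fibres of $F$ is connected. The second of two
consecutive modifications can then be deformed to the inverse of the first.
This gives 1, the remaining cases being obvious.

Chains of a given length starting at a given bundle form a projective variety.
Applying the first paragraph to a geometric generic point of $\BB$, we see that
an irreducible projective variety dominates $\BB$. This gives 2.
\end{proof}

\begin{lem}\label{seesaw}
Fix $E_*\in\BB$ and integers $r,a$. There is a line bundle $\LL_0$ on $\BB$,
trivialized at $E_*$, with the following property. For any family $G$ of
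perfect complexes on $C$ of rank $r$ and Euler characteristic $a$, parametrized
by $S$, there is a unique isomorphism on $S\times\BB$
$$\det R\Gamma(G\otimes E_*)\otimes\det R\Gamma(G\otimes E)^{-1}\cong\LL_0$$
which is the identity along $S\times\{E_*\}$.
\end{lem}

\begin{proof}
Uniqueness follows from lemma \ref{components}.2, so existence is local on $S$.
Locally the class of $G$ is a linear combination of the classes of $\cO$ and of
sheaves $\cO_\Delta$, with $\Delta$ a relative effective divisor. The universal
determinant is $\det E_*\boxtimes\lambda$, so $\cO_\Delta$ contributes
$\lambda^{-\deg\Delta}$.
\end{proof}

On $\BB\times\BB'$ let $L$ and $L'$ be the restrictions of $\PF(E\otimes F)$ to
two slices. By lemma \ref{seesaw}, $\PF(E\otimes F)\otimes(L\boxtimes L')^{-1}$
comes from a $\mu_2$-torsor, which is trivial on both slices. It is trivial by
the K\"unneth formula, so $\PF(E\otimes F)\cong L\boxtimes L'$ as claimed in
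the introduction. Both theorems will follow from the next statement.

\begin{prop}\label{span}
Let $F_*$ be any $\omega$-orthogonal bundle of rank $k$, with
$(n,k)\neq(1,1)$, and let $L=L_{F_*}$. Then $H^0(\BB,L)$ is finite-dimensional
and is spanned by the $\theta_F$, where $F$ has the rank, determinant and
parity of $F_*$. Moreover $H^i(\BB,L)=0$ for $i>0$.
\end{prop}

\subsection{Auxiliary choices}\label{choices}

The following notation is fixed until proposition \ref{span} is proved. Let
$I\subset F_*$ be an isotropic subbundle of maximal rank $r$, and put
$F_0=I^\perp/I$. Then $F_0$ is anisotropic over $K(C)$, so its rank $\epsilon$
is at most $2$, and $k=2r+\epsilon$. Let $\BB^\circ\subset\BB$ be a
quasi-compact open substack as in lemma \ref{components}.2, and fix
$E_*\in\BB^\circ$. Choose an integer $a\equiv\chi(I)\bmod2$, large with respect
to these data, and put
$$\delta=na,\qquad \mu=\left\lceil\frac{a+r(g-1)}{n+r}\right\rceil,\qquad
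\beta=(n-1)\mu .$$
Since $a$ is large,
\begin{equation}\label{alarge}
a>\beta+(n+1)g .
\end{equation}
We call a vector bundle $N$ \emph{negative} if its Harder--Narasimhan slopes
are at most $1-\mu$. Then $N\otimes F_0$, $N\otimes N\otimes\omega$ and
$N\otimes E_0\otimes\omega$, for $E_0\in\BB^\circ$, have no sections.

Let $V$ be a bundle of rank $n+r$ and degree $-a-r(g-1)$ with slopes in
$[-\mu,1-\mu]$. This is an open condition, satisfied by a suitable sum of line
bundles. On the stack of vector bundles $E$ of rank $n$ and degree $0$ we put
$$\LL=\det R\Gamma\big((V^\vee-E^\vee)\otimes(E_*-E)\big).$$
Apply lemma \ref{seesaw} with $S=\BB$ and $G=V^\vee\oplus E^\vee[1]$, and
restrict to the diagonal. Together with \eqref{reduction} this gives
\begin{equation}\label{LL}
\LL|_\BB=\LL_0,\qquad L\cong\LL_0\otimes\PF(E\otimes F_0).
\end{equation}

\section{The Clifford complex}

In this section we rewrite $\PF(E\otimes F_0)$ so that the quadratic form on
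$E$ becomes a variable. Let $P$ be a vector bundle on $C\times S$, with $S$ of
finite type. Let $D$ be a large multiple of $x$, and let $D'$ be an effective
divisor avoiding $x$, of degree large compared to $\deg D$. We have vector
bundles on $S$
$$A=H^0(P\otimes F_0(D)),\qquad M=\frac{P\otimes F_0(D)}{P\otimes F_0(-D)},
\qquad B=\frac{P\otimes F_0}{P\otimes F_0(-D)},$$
$$R=(\sym^2P\otimes\omega)|_{D'},\qquad Q=H^1(\sym^2P\otimes\omega(-D')).$$
The form on $F_0$ gives a symmetric product $v\cdot w$ on $P\otimes F_0$ with
values in $\sym^2P\otimes\omega$. Taking coboundaries at $D'$ and at $2D$, we
get a map $\partial:R\ra Q$ and a symmetric form $[v\cdot w]$ on $M$ with
values in $Q$. The subbundle $B$ is isotropic, and
\begin{equation}\label{residue}
[v\cdot w]+\partial(v\cdot w|_{D'})=0\qquad\text{for }v,w\in A.
\end{equation}
Let $\Cl$ be the Clifford algebra of $M$ over $\sym\,Q$, with $v^2=[v\cdot v]$,
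and let $\bS=\Cl/\Cl\cdot B$. We define
$$\Phi(P)=\Gamma(A)\otimes\ext R\otimes\bS ,$$
with $\Gamma^iA\otimes\ext^jR\otimes\bS$ in cohomological degree $-i-j$, and
with differential
\begin{equation}\label{diff}
d=\partial+\sum_i v_i^*\,v_i+\gamma,\qquad
\gamma=\sum_{i,j}v_i^*v_j^*\,(v_i\cdot v_j|_{D'})\wedge{} .
\end{equation}
Here $\partial$ is the Koszul differential, $(v_i)$ is a local basis of $A$
acting on $\bS$ by Clifford multiplication, and the dual basis $(v_i^*)$ acts
on $\Gamma(A)$ by contraction. The $v_i$ are made to anticommute with
$\partial$ and $R$. Then $d^2=0$ by \eqref{residue}.

The complex $\Phi(P)$ is functorial in $P$ and commutes with base change. Its
part $\Phi_\delta(P)$ of degree $\delta$ for the homotheties of $P$ is a finite
complex of vector bundles. Filter it by the total degree in $A$ and $M$. The
associated graded is the tensor product of the Koszul complexes of $A\ra M/B$
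and $R\ra Q$. So by \cite{I} I.4.3 the graded pieces are
\begin{equation}\label{graded}
\ext^j\big(R\Gamma(P\otimes F_0)[1]\big)\otimes
\sym^m\big(R\Gamma(\sym^2P\otimes\omega)[1]\big),\qquad j+2m=\delta .
\end{equation}
In particular a change of $D$ or $D'$ changes $\Phi_\delta(P)$ by a natural
quasi-isomorphism. We always take these divisors large enough for the finitely
many families in use.

Suppose that $S$ is quasi-projective. We extend $\Phi_\delta$ to finite
complexes of vector bundles in degrees $\leq0$ by applying it to the associated
simplicial bundle \cite{DP}. The graded pieces are still given by
\eqref{graded}. Hence $\Phi_\delta$ preserves quasi-isomorphisms, and defines a
functor on the derived category of such complexes, with values in perfect
complexes on $S$.

Let $E_0$ be a family of orthogonal bundles. By Serre duality its form is a
linear form on $Q(E_0)$. It kills $\partial R$ and turns $[v\cdot w]$ into the
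residue form. This gives a morphism
$$\ev:\Phi(E_0)\lra\PF(E_0\otimes F_0).$$
For a vector bundle $\HH$ on $S$, the tautological map $\HH\ra\cO$ on
$\Spec\sym\,\HH$, followed by $\ev$, gives
\begin{equation}\label{polar}
\Phi_\delta(E_0\otimes\HH)\lra\PF(E_0\otimes F_0)\otimes\sym^\delta\HH .
\end{equation}
This is natural in $\HH$, so it extends to complexes $\HH$ in degrees $\leq0$.

\section{Extension to degenerate forms}

For a vector bundle $G$ let $m(G)\geq0$ be the largest degree of a subsheaf.
Let $\UU$ be the quasi-compact stack of vector bundles $E$ of rank $n$ and
degree $0$ with $m(E)\leq\beta$. As $a$ is large, $\BB^\circ$ maps to $\UU$.

\begin{prop}\label{extension}
For every $t\in H^i(\BB,L)$ there is a class
$\tilde t\in H^i(\UU,\LL\otimes\Phi_\delta(E))$ such that $\ev(\tilde t)=t$ on
$\BB^\circ$.
\end{prop}

The proof occupies this section. Put $J=(n+1)(\beta+1)$, and let
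$\UU'\supset\UU$ be defined by $m(E)\leq(J+1)\beta$. The vector bundle
$\pi:\XX=\Spec\sym\,Q\ra\UU'$ is a smooth stack, which parametrizes pairs
$(E,q)$ with $q\in H^0(\sym^2E^\vee(D'))$. We have $\Phi(E)=\pi_*\CC$ for a
complex $\CC$ of vector bundles on $\XX$.

\subsection{The complex $\CC$}

\begin{lem}\label{perfect}
The complex $\CC$ is perfect, and is acyclic where $q$ has a pole. On the open
set where $q$ is generically non-degenerate, it is a resolution of the line
bundle $\PF(E\otimes F_0)$ on the closed substack of orthogonal bundles.
\end{lem}

\begin{proof}
Filter $\CC$ by placing $\Gamma^iA\otimes\ext^jR\otimes\bS$ in filtration
$i+2j$. The associated graded is
\begin{equation}\label{koszul}
\big(\Gamma(A)\otimes\ext R,\gamma\big)\otimes\bS .
\end{equation}
The first factor is the graded dual of the Koszul complex of the quadrics
$v\mapsto v\cdot v|_{D'}$ on $A$. These quadrics have no common zero $v\neq0$.
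Indeed $v\cdot v\neq0$ because $F_0$ is anisotropic, and this section of
$\sym^2E\otimes\omega(2D)$ cannot vanish on the large divisor $D'$. So the
Koszul homology is finite over $\UU'$, and only finitely many graded pieces
fail to be acyclic. Hence $\CC$ is perfect.

For $\rho\in R$, the operator $\rho\wedge{}$ is a homotopy from the function
$\partial\rho$ to zero. So $\CC$ is supported on the zero scheme of
$\partial R$, which is the locus where $q$ has no pole. Since $\deg E=0$, a
regular and generically non-degenerate $q$ is non-degenerate. The stack of
orthogonal bundles has dimension $\binom n2(g-1)=\dim\XX-\mathrm{rk}\,R$. So on
the open set in question $(\ext R,\partial)$ resolves its structure sheaf.
Filtering by $i$, we find that $\CC$ is quasi-isomorphic to
$\Gamma(A)\otimes\bS$ restricted to this substack. There $A$ is Lagrangian and
$\bS$ is locally free of rank one over $\ext A$, so this complex resolves
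$\bS/A\bS=\PF(E\otimes F_0)$.
\end{proof}

\subsection{A stratification}

For $(E,q)\in\XX$ let $E'$ be the kernel of $q:E\ra E^\vee(D')$ and let
$E''=E/E'$. Write $b$ and $d$ for the rank and degree of $E'$. The flattening
stratification of $\mathrm{coker}\,q$ has finitely many locally closed strata
$\cS_{b,d}$, and $(b,d)$ increases lexicographically under specialization. The
stratum $\cS_{b,d}$ classifies subbundles $E'\subset E$ together with a
generically non-degenerate $q''\in H^0(\sym^2E''^\vee(D'))$. If $q$ has no
pole, then $E''\subset E''^\vee$. So the support of $\CC$ meets only strata
with $d\geq0$.

We need an open substack in which these strata are stable under degeneration of
$E$ to $E'\oplus E''$. The condition $m(E')\leq\beta$ is open, by properness of
Quot schemes, and we impose it. Number the strata with $0\leq b\leq n$ and
$0\leq d\leq\beta$ as $\cS_1,\dots,\cS_J$, in decreasing lexicographic order.
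On them
$$m(E'')\leq m(E)\leq m(E'')+\beta .$$
For each $j$ remove the closure of the locus $\{m(E'')>j\beta\}\subset\cS_j$,
and call the remaining open substack $\WW$. A point of the $j$-th closure has
$m(E)>j\beta$. If it lies in $\cS_i$ with $i<j$, it therefore has
$m(E'')>i\beta$. Hence $\WW\supset\pi^{-1}(\UU)$, and
$$\WW\cap\cS_j=\{m(E')\leq\beta,\ m(E'')\leq j\beta\}.$$
These conditions involve only $E'$ and $E''$, and they imply $E\in\UU'$. They
define bounded families independent of $D'$. So for $D'$ large, $\WW\cap\cS_j$
is open in a vector bundle over the smooth stack of pairs $E'\subset E$, and is
smooth.

\begin{lem}\label{local}
If $\cS=\WW\cap\cS_{b,d}$ with $b\geq1$, then the cohomology of
$\LL\otimes\CC$ with supports in $\cS$ vanishes.
\end{lem}

\begin{proof}
We may assume $0\leq d\leq\beta$. At a split point $E=E'\oplus E''$ let $\Gm$
act with weight $1$ on $E'$ and $0$ on $E''$. The Rees construction gives a
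morphism $[\mathbb{A}^1/\Gm]\times\cS\ra\cS$, where the coordinate on
$\mathbb{A}^1$ has weight $-1$. It is the identity over $1$ and has split
values over $0$.

Let $\FF$ be a perfect complex on $\cS$ such that the cohomology of its fibres
at split points has only negative weights. By the graded Nakayama lemma, its
pull-back to $[\mathbb{A}^1/\Gm]\times\cS$ has zero direct image on $\cS$. The
identity of $R\Gamma(\cS,\FF)$ factors through the cohomology of this
pull-back, so $R\Gamma(\cS,\FF)=0$.

Let $\nu$ be the normal bundle of $\cS$. The local cohomology of
$\LL\otimes\CC$ has an increasing filtration with graded pieces
$$(\LL\otimes\CC)|_\cS\otimes\det\nu\otimes(\sym^j\nu^\vee)^\vee
[-\mathrm{rk}\,\nu],\qquad j\geq0 .$$
It remains to check that these have negative weights. Comparing the tangent
complexes of $\XX$ and $\cS$ at a split point, we find
$$\nu=R\Gamma(E'^\vee\otimes E''^\vee(D'))+R\Gamma(\sym^2E'^\vee(D'))
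-R\Gamma(E'^\vee\otimes E'')$$
as a virtual representation. The three terms have weights $-1,-2,-1$, so $\nu$
has negative weights. Riemann--Roch gives
\begin{align*}
\wt\det\nu&=2d+b(b+1)(g-1)-b(n+1)\deg D', & \wt\LL&=-rd-ab,\\
\wt\det R&=b(n+1)\deg D', & \wt\det A&=\epsilon d+b\epsilon\deg D .
\end{align*}
To bound the weights of $\CC$ we use \eqref{koszul}. The fibre of $\bS$ is
$\ext(M/B)$ as a representation, so its weights are at most $b\epsilon\deg D$.
The Koszul complex $\sym\,A^\vee\otimes\ext R^\vee$ has weights $\leq0$ and
homology of finite length. By local duality, its graded dual is
quasi-isomorphic to a shift of its own tensor product with
$\det R\otimes\det A^{-1}$. So the cohomology of the first factor of
\eqref{koszul} has weights at most $\wt\det R-\wt\det A$. Adding up, all
weights are at most
$$(2-r-\epsilon)d+b(b+1)(g-1)-ab .$$
Since $r+\epsilon\geq1$ and $0\leq d\leq\beta$, this is negative by
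\eqref{alarge}.
\end{proof}

\begin{proof}[Proof of proposition \ref{extension}]
By lemmas \ref{perfect} and \ref{local}, $H^i(\WW,\LL\otimes\CC)$ is the
cohomology of $\LL\otimes\PF(E\otimes F_0)$ on the stack of orthogonal bundles
in $\WW$. By \eqref{LL}, $t$ gives such a class, taken to be zero off $\BB$.
Restrict it to $\pi^{-1}(\UU)$ to get a class in $H^i(\UU,\LL\otimes\Phi(E))$.
Homotheties of $E$ act on $\LL$ with weight $-na$, so only $\Phi_\delta(E)$
contributes.
\end{proof}

\section{A trace formula}

Let $T$ be a smooth affine variety with a smooth map to the stack of bundles
$V$ of section \ref{choices}. Let $\bZ\ra T$ be the relative Quot scheme of
exact sequences
$$0\lra E^\vee\lra V^\vee\lra N^\vee\lra0,\qquad
\mathrm{rk}\,E=n,\quad\deg E=0 .$$
The coherent sheaf $N^\vee$ has rank $r$ and Euler characteristic $a$. It may
have torsion, and $N$ denotes its derived dual, the complex $[V\ra E]$ in
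degrees $0,1$. The bound on the slopes of $V$ shows that $E\in\UU$.

The stack of extensions of $N^\vee$ by $E^\vee$ is smooth over the smooth stack
of pairs $(E,N^\vee)$. Hence $\bZ$ is smooth of dimension $\dim T+\delta$, and
is smooth over the stack of coherent sheaves $N^\vee$. From now on $V$ is a
general point of $T$, and $Z$ is the fibre over it. This is a projective local
complete intersection of dimension $\delta$, with tangent complex
$R\Gamma(N^\vee\otimes E)$.

For $E_0\in\BB^\circ$, the spaces $U=H^0(N^\vee\otimes E_0)$ form a vector
bundle of rank $\delta$ on $\bZ\times\BB^\circ$. Put
$\cA=\det H^0(N^\vee\otimes E_*)$. Then
$$\det U=\cA\boxtimes\LL_0^{-1},\qquad \LL|_Z=\omega_Z\otimes\cA .$$
Apply $\Phi_\delta$ and \eqref{polar} to the canonical map
$N[1]\ra E_0\otimes U^\vee[1]$. This gives
\begin{equation}\label{sigma}
\sigma:\Phi_\delta(N[1])\lra
\PF(E_0\otimes F_0)\otimes\ext^\delta U^\vee[\delta]
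=\cA^{-1}\boxtimes L[\delta].
\end{equation}
It is defined on $\bZ\times S$ for every quasi-projective $S\ra\BB^\circ$,
compatibly with base change. We write $\sigma_{E_0}$ when $S$ is a point.

Now let $S$ parametrize the pairs $(E_0,\alpha)$, with $E_0\in\BB^\circ$ and
$\alpha:E_0^\vee\ra V^\vee$ an injective map of sheaves. It is open in the
vector bundle $H=\Hom(E_0^\vee,V^\vee)$ over $\BB^\circ$, and it surjects onto
$\BB^\circ$. The image of $\alpha$ defines a quasi-affine map $z:S\ra Z$, so
$S$ is a quasi-projective scheme.

\begin{prop}\label{trace}
Let $t\in H^i(\BB,L)$, and let
$\bar t\in H^i(Z,\omega_Z\otimes\cA\otimes\Phi_\delta(N[1]))$ be the image of
$\tilde t|_Z$ under $E\ra N[1]$. Then, up to a universal sign,
$$t|_S=\mathrm{tr}_Z\,\sigma(\bar t)\qquad\text{in }H^i(S,L),$$
where $\mathrm{tr}_Z:R\Gamma(Z,\omega_Z)[\delta]\ra K$ is the trace map.
\end{prop}

\begin{proof}
On $Z\times S$ let $\HH=R\Gamma(E^\vee\otimes E_0)^\vee=[U^\vee\ra H^\vee]$, in
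degrees $-1,0$. The canonical maps form a commutative square
$$\begin{CD}
E @>>> E_0\otimes\HH\\
@VVV @VVV\\
N[1] @>>> E_0\otimes U^\vee[1].
\end{CD}$$
By \eqref{polar}, the top arrow sends $\tilde t$ to a class
$$\tau\in H^i(Z\times S,\ \omega_Z\otimes\det U\otimes\sym^\delta\HH\otimes L).$$
Here $\sym^\delta\HH=[\ext^\delta U^\vee\ra\cdots\ra\sym^\delta H^\vee]$, and
$\sigma(\bar t)$ is the image of $\tau$ under the projection to the leftmost
term. Evaluation at $\alpha\in H$ maps $\sym^\delta\HH$ to the Koszul complex
of the section $\bar\alpha$ of $U$ induced by $\alpha$. This map is the
identity on the leftmost term.

The section $\bar\alpha$ vanishes where $\alpha$ factors through $E^\vee$. An
injective map between bundles of equal rank and degree is an isomorphism. So
the zero scheme of $\bar\alpha$ is the graph of $z$, and the Koszul complex
resolves its structure sheaf. Along the graph $E=E_0$, and $d\bar\alpha$ is, up
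to sign, the resulting identification of the tangent space
$H^0(N^\vee\otimes E)$ with $U$. It trivializes $\omega_Z\otimes\det U$. By the
compatibility of the trace with Koszul complexes \cite{H},
$\mathrm{tr}_Z\,\sigma(\bar t)$ is the restriction of $\tau(\alpha)$ to the
graph, in this trivialization.

On the graph, the composite $E\ra E_0\otimes\HH\map{\alpha}E_0$ is the
identity. The identification $\LL=\LL_0$ obtained there is that of \eqref{LL},
by the uniqueness in lemma \ref{seesaw}. So this restriction is
$\ev(\tilde t)=t$.
\end{proof}

\section{Orthogonal extensions}

Put $\GG=\Phi_\delta(N[1])^\vee[\delta]$, a perfect complex on $\bZ$. We regard
$\sigma_{E_0}$ as an element of $H^0(\bZ,\GG\otimes\cA^{-1})\otimes L|_{E_0}$.
The aim of this section is the following result.

\begin{prop}\label{kernel}
\begin{enumerate}
\item The complex $\GG$ has cohomology in degree $0$ only.
\item Let $E_1,\dots,E_h\in\BB^\circ$ and $c_i\in(L|_{E_i})^\vee$. Suppose that
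$\sum c_i\theta_F(E_i)=0$ for all $F$ with the rank, determinant and parity of
$F_*$. Then $\sum c_i\sigma_{E_i}=0$.
\end{enumerate}
\end{prop}

\subsection{Negative bundles}

In this subsection $N$ is any family of negative vector bundles. Let $Y(N)$
classify the $\omega$-orthogonal bundles with an isotropic subbundle
$N\otimes\omega$ and an isometry
$(N\otimes\omega)^\perp/(N\otimes\omega)\cong F_0$. These bundles are obtained
from $(N\otimes\omega)\oplus F_0\oplus N^\vee$, with the quadratic form
$\langle\xi,u\rangle+(y,y)$ at $(\xi,y,u)$, by regluing at $x$. The gluing map
$\mathsf g(f,e)$ is the exponential of the endomorphism
\begin{equation}\label{unipotent}
u\mapsto-f(u)+e(u,\cdot),\qquad y\mapsto2(f,y),\qquad\xi\mapsto0 ,
\end{equation}
whose cube is zero. Here $f$ is a meromorphic germ of $N\otimes F_0$, and $e$
is a skew meromorphic germ of $N\otimes N\otimes\omega$. Thus $Y(N)$ is the
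double quotient of a unipotent group, which depends functorially on $N$, by the
subgroups of elements regular on $C-x$ and at $x$.

As $N$ is negative, $Y(N)$ is a torsor under $H^1(\ext^2N\otimes\omega)$ over
the vector bundle $H^1(N\otimes F_0)$. Locally on the base, linear lifts of
these two spaces to germs $e$ and $f$ give coordinates. We grade the algebra
$\Psi(N)$ of functions on $Y(N)$ by $\deg f=1$ and $\deg e=2$.

Let $f^{(i)}$ be the copy of $f$ in the $i$-th summand of
$N^{\oplus\delta}\otimes F_0$. Let $e^{(ij)}$ be the copy of $e$ in the
$(i,j)$ summand of $\sym^2(N^{\oplus\delta})\otimes\omega$. Let $\mathfrak A$
be the algebra generated by the meromorphic germs of these two bundles, the
latter being central, with relations $v^2=v\cdot v$. With auxiliary odd
variables $\xi_1,\dots,\xi_\delta$ we set
\begin{equation}\label{ghat}
\hat{\mathsf g}(f,e)=\exp\Big(\sum_i\xi_if^{(i)}
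+\sum_{i<j}\xi_j\xi_i\,e^{(ij)}\Big).
\end{equation}
The coefficient of $\xi_\delta\cdots\xi_1$ is
$$c(f,e)=\sum\pm\,e^{(i_1j_1)}\cdots e^{(i_mj_m)}\,
f^{(h_1)}\wedge\dots\wedge f^{(h_{\delta-2m})}\in\mathfrak A .$$
The sum runs over the partitions of $\{1,\dots,\delta\}$ into pairs and
singletons, and $\wedge$ is the antisymmetrized Clifford product, which is
defined over $\mathbb Z[1/2]$. The other coefficients have the same form. So
\eqref{ghat} makes sense over $\mathbb Z[1/2]$, and universal identities for it
may be checked over $\mathbb Q$.

\begin{lem}\label{negative}
There is a natural isomorphism
$\Phi_\delta(N[1])^\vee[\delta]\cong\Psi_\delta(N)$. Under it, the map
$\sigma$, defined for $N$ as in \eqref{sigma}, takes on
$u_1,\dots,u_\delta\in\Hom(N,E_0)$ the value
\begin{equation}\label{value}
\sigma(u_1\wedge\dots\wedge u_\delta)
=\ev\big(\Phi(u_1,\dots,u_\delta)\,c(f,e)\big).
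\end{equation}
\end{lem}

\begin{proof}
By \eqref{graded}, each $\Phi_\delta(N^{\oplus i})$ has cohomology in degree
$0$ only, and we identify it with that cohomology. By \eqref{graded} and
d\'ecalage, $\Phi_\delta(N[1])$ has cohomology in degree $-\delta$ only. In the
normalized complex, the term of degree $-\delta$ is the multilinear part of
$\Phi_\delta(N^{\oplus\delta})$. Its cycles are the elements killed by each map
which adds two adjacent copies of $N$. As $2$ is invertible, these are the
elements on which the symmetric group acts by the sign. They form a bundle with
graded pieces
\begin{equation}\label{cycles}
\Gamma^jH^1(N\otimes F_0)\otimes\Gamma^mH^1(\ext^2N\otimes\omega),
\qquad j+2m=\delta .
\end{equation}

Now $\Phi(N^{\oplus\delta})$ is the quotient of $\mathfrak A$ by the sum of the
right ideal generated by germs regular on $C-x$ and the left ideal generated by
germs regular at $x$. The map $\mathsf g\mapsto\hat{\mathsf g}$ is
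multiplicative. Indeed, in both \eqref{unipotent} and \eqref{ghat} the terms
$e$ are central, and the commutator of the terms $f$ and $f'$ is the term
$$e(u,u')=2(f(u),f'(u'))-2(f(u'),f'(u)).$$
So the class of $c(f,e)$ in $\Phi_\delta(N^{\oplus\delta})$ depends only on the
point of $Y(N)$. It is antisymmetric, hence a cycle. Pairing with it gives a
natural map $\Phi_\delta(N[1])^\vee[\delta]\ra\Psi_\delta(N)$. The part of
$c(f,e)$ of bidegree $(j,m)$ has leading term $f^{[j]}\otimes e^{[m]}$ in
\eqref{cycles}, so this map is an isomorphism. Formula \eqref{value} is the
definition of \eqref{polar} in simplicial degree $\delta$.
\end{proof}

\subsection{The complex $\GG$}

We return to $N=[V\ra E]$ and work locally on $\bZ$. The only property of this
presentation that we use is that $V$ is negative. Choose a negative bundle
$V_1$ with a surjection onto $E$, and let
$$N^i=\ker\big(V\oplus V_1^{\oplus(i+1)}\ra E\big),\qquad N_1=N^0 .$$
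The $N^i$ form a cosimplicial negative bundle: cofaces insert a zero and
codegeneracies add two coordinates. It corresponds to the complex
$[N_1\map{\varphi}V_1]\simeq N$. We have $N^1\cong N_1\oplus V_1$, with cofaces
$(1,0)$ and $(1,\varphi)$, and an exact sequence
$$0\lra V_1^\vee\lra N_1^\vee\lra N^\vee\lra0 .$$

The cosimplicial bundle $V_1^{\oplus(\bullet+1)}$ is contractible. Hence in
each simplicial degree, the map from $\Phi_\delta([V\ra E])$ to
$\Phi_\delta([V\oplus V_1^{\oplus(\bullet+1)}\ra E])$ is a cosimplicial
homotopy equivalence; here the brackets are in degrees $-1,0$. Only simplicial
degrees $\leq\delta$ survive normalization. By lemma \ref{negative} we conclude
that \emph{$\GG$ is the part of degree $\delta$ of the simplicial algebra
$\RR=\Psi(N^\bullet)$}.

Each $\Psi(N^i)$ is smooth over $\bZ$. Its module of differentials is an
extension of the pull-backs of $H^0(N^{i\vee}\otimes F_0)$ and
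$H^0(\ext^2N^{i\vee})$. So the cotangent complex of $\RR$ over $\bZ$ is an
extension of the pull-backs of $R\Gamma(N^\vee\otimes F_0)$ and
$R\Gamma(L\ext^2N^\vee)$. From here on we write $L\ext^2$ for the derived and
$\ext^2$ for the ordinary exterior square. This cotangent complex has
Tor-amplitude $[-1,0]$. Therefore $\RR$ is locally a Koszul algebra on a smooth
scheme (\cite{KR} section 2), of virtual dimension
$$v=\dim\bZ+\chi(N^\vee\otimes F_0)+\chi(L\ext^2N^\vee).$$

The scheme $Y=\Spec\pi_0\RR$ is the equalizer of the two maps
$Y(N_1)\ra Y(N^1)$. It lies over the vector bundle $\Ext^1(N^\vee,F_0)$. Over
this bundle it is cut out by equations which are affine-linear in $e$, and
whose linear parts define $\Spec\sym\,H^0(\ext^2N^\vee)$.

Let $F_1$ be the universal bundle of $Y(N_1)$, restricted to $Y$. By definition
of $Y$, the bundle $F_1\oplus(V_1\otimes\omega)\oplus V_1^\vee$ has an isometry
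inducing $(u,w)\mapsto(u+\varphi^\vee w,w)$ on the quotient
$N_1^\vee\oplus V_1^\vee$. Restrict it to $V_1^\vee$. Since
$\Hom(V_1^\vee,V_1\otimes\omega)=0$, we obtain an \emph{isotropic} lift
$$j:V_1^\vee\lra F_1$$
of the inclusion $V_1^\vee\subset N_1^\vee$. We call a point of $Y$ \emph{good}
if $j$ is injective on every fibre. This is an open condition, and it holds
when $N^\vee$ is locally free. At a good point put
$F=j(V_1^\vee)^\perp/j(V_1^\vee)$. By \eqref{reduction} and the choice of $a$,
this bundle has the rank, determinant and parity of $F_*$.

\begin{lem}\label{theta}
At a good closed point $y\in Y$, the section $E_0\mapsto\sigma_{E_0}(y)$ of
$L|_{\BB^\circ}$ is a constant multiple of $\theta_F$.
\end{lem}

\begin{proof}
By lemma \ref{components}.2 it suffices to show that, locally on $\BB^\circ$,
its square is a unit times the determinant of $R\Gamma(E_0\otimes F)$. Write
$$U_1=H^0(N_1^\vee\otimes E_0)=U'\oplus W,\qquad W=H^0(V_1^\vee\otimes E_0),$$
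so that $U'\cong U$. Let $(u_i)$ be a basis of $U'$, with dual basis $(\xi_i)$.
By naturality for $N\ra N_1$, our section is given by \eqref{value} for $N_1$.

Let $A,B\subset M$ be the Lagrangians attached to $E_0\otimes F_0$. In
\eqref{ghat} substitute $f(u_i)\in M$ for $f^{(i)}$ and $\Res_x\,e(u_i,u_j)$
for $e^{(ij)}$. The result $\hat{\mathsf g}'$ lies in the spin group of
$U'^\vee\oplus M\oplus U'$. It lifts the isometry $\mathsf g'$ defined by the
formulas \eqref{unipotent}, as one sees by taking commutators of the exponent
with $u_i$ and with $M$. The value \eqref{value} is the class of
$\hat{\mathsf g}'$ modulo $A\oplus U'$ on the left and $B\oplus U'$ on the
right. So it is the Pfaffian of the Lagrangians $A\oplus U'$ and
$\mathsf g'(B\oplus U')$. Its square is the determinant of
\begin{equation}\label{cech}
A\oplus B\oplus U'\lra M\oplus U'^\vee,\qquad
(v,w,u)\mapsto\mathsf g'(w+u)-u-v .
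\end{equation}

The same complex with $U_1$ in place of $U'$ computes
$R\Gamma(E_0\otimes F_1)$. It is obtained from the \v Cech complex of the
gluing by using
$H^1(N_1^\vee\otimes E_0)=H^0(N_1\otimes\omega\otimes E_0)=0$. Now $F$ is the
cohomology of the monad $V_1^\vee\ra F_1\ra V_1\otimes\omega$. So to get
$R\Gamma(E_0\otimes F)$ we divide the source by $j(W)$, and replace the target
by the kernel of a map to $W^\vee$ which extends the restriction
$U_1^\vee\ra W^\vee$. The subspace $j(W)$ is complementary to
$A\oplus B\oplus U'$, and that kernel projects isomorphically onto
$M\oplus U'^\vee$. The result is \eqref{cech}.
\end{proof}

\subsection{A dimension count}

Let $\cO_\Delta\subset N^\vee$ be a subsheaf, with $\Delta$ an effective
divisor. At a point of $Y$, let
$f_\Delta\in\Ext^1(\cO_\Delta,F_0)=F_0(\Delta)|_\Delta$ be the restriction of
$f$. We claim that
\begin{equation}\label{isotropic}
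(f_\Delta,f_\Delta)=0\quad\text{on }\Delta .
\end{equation}
Let $\zeta$ be a local equation of $\Delta$, and lift a generator of
$\cO_\Delta$ to $u\in N_1^\vee$ and then to $\tilde u\in F_1$. The section
$j(\zeta u)-\zeta\tilde u$ lies in $(N_1\otimes\omega)^\perp$ and represents
$\pm f_\Delta$. It is congruent modulo $\zeta$ to the isotropic section
$j(\zeta u)$. This proves \eqref{isotropic}, also in families.

Stratify $\bZ$ by the type of the torsion subsheaf $\mathcal T\subset N^\vee$.
Let $x_1,\dots,x_s$ be its support, $l_i$ its length at $x_i$, $l=\sum l_i$,
and $l'$ the length of $\ext^2\mathcal T$. Decomposing $\mathcal T$ into cyclic
summands gives
$$\dim\End\,\mathcal T=l+2l',\qquad
h^0(\ext^2N^\vee)=\chi(L\ext^2N^\vee)+l+l' .$$
Since $\bZ$ is smooth over the stack of coherent sheaves, the stratum has
codimension $rl+l+2l'-s$. Let $c$ be the codimension of the conditions
\eqref{isotropic} in $\Ext^1(N^\vee,F_0)$. The part of $Y$ over the stratum has
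dimension at most
\begin{equation}\label{count}
v-(rl+l'+c-s).
\end{equation}
The group $\Ext^1(N^\vee,F_0)$ surjects onto $\Ext^1(\cO_\Delta,F_0)$, so
$c\geq s$ if $\epsilon>0$. If $\epsilon=0$, then $rl\geq s$. Hence
$\dim Y\leq v$, and the equations of the Koszul algebra form a regular
sequence. So $\RR\simeq\cO_Y$, and $Y$ is a local complete intersection of pure
dimension $v$. This proves proposition \ref{kernel}.1.

\subsection{Proof of proposition \ref{kernel}.2}

Since $\GG$ is a sheaf, the assertion is local on $\bZ$. Since $Y$ has no
embedded points, it suffices to show that the function $\sum c_i\sigma_{E_i}$
is zero near each generic point of $Y$. By lemma \ref{theta} this holds at
every generic point which is good and reduced. Generic points lie over strata
with $rl+l'+c=s$, and we examine these.

\subsubsection{$k\geq3$}
Here $r\geq2$, or $r=1$ and $\epsilon>0$. So $\mathcal T=0$. Over this stratum
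$Y$ is smooth and all points are good.

\subsubsection{$k=2$, $r=1$}
Here $\epsilon=0$ and $l=s$, so $\mathcal T$ is reduced. Near $x_i$, the family
$N^\vee$ is \'etale locally the cokernel of
$(\zeta-\zeta_i,w_i):\cO\ra\cO^2$. Here $\zeta$ is a coordinate on $C$, and by
versality the $w_i$ are part of a system of coordinates on $\bZ$. Thus
$H^0(\ext^2N^\vee)=\bigoplus\cO/(w_i)$, and $Y$ has equations $w_ie_i=0$ in
$\bZ\times\mathbb A^s$. It is reduced, and at the generic point over the
stratum all $e_i$ are nonzero.

If $j$ were not injective at $x_i$, the preimage $G\subset N_1^\vee$ of the
torsion at $x_i$ would lift to $F_1$. The extension class $e$ would then kill
$H^0(G\otimes N_1^\vee)$, which forces $e_i=0$. So the generic point is good.

\subsubsection{$k=2$, $r=0$}
Whenever $r=0$ we must have $l'=0$ and $c=s$. So we may work over the open set
where $N^\vee\cong\cO_\Delta$, which is smooth over the symmetric product of
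$C$. There $\ext^2N^\vee=0$, so $Y$ is a closed subscheme of the scheme
$Y'\subset\Ext^1(\cO_\Delta,F_0)$ defined by the $a$ equations
\eqref{isotropic}. The expected dimension of $Y'$ is $v$.

For $\epsilon=2$ we have $c=l$, so $\Delta$ is reduced. At a generic point of
$Y$ the values of $f$ at all $x_i$ are nonzero, since otherwise the dimension
would be less than $v$. At such a point $Y'$ is smooth of dimension $v$, so $Y$
is reduced. The proof of \eqref{isotropic} shows that $j(\zeta u)$ does not
vanish at $x_i$. As $\zeta u$ spans the kernel of $V_1^\vee\ra N_1^\vee$ at
$x_i$, the point is good.

\subsubsection{$k=1$}
We keep the notation of the previous case. Now $c=\sum\lceil l_i/2\rceil$, so
all $l_i\leq2$.

First, each $\sigma_{E_0}$ vanishes identically over the open set where
$\Delta$ has a simple point. \'Etale locally $N^\vee$ then has a direct summand
of length $1$, and we may compute $\GG$ from a presentation of $N$ which is a
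corresponding direct sum. Let $\Gm$ scale this summand. It acts on $\det U$
with weight $n$. So by naturality $\sigma_{E_0}$ is homogeneous of degree $n$
in the value of $f$ at the simple point. The square of this value is zero by
\eqref{isotropic}, and $n\geq2$.

Suppose finally that all $l_i=2$. Near $x_i$ write $\Delta=\{\zeta^2=w\}$ and
$f_\Delta=f_0+f_1\zeta$. The equations of $Y'$ are
$$f_0^2+wf_1^2=0,\qquad 2f_0f_1=0 .$$
At a generic point of $Y$ over the stratum we have $w=f_0=0$ and, by dimension,
$f_1\neq0$. So $Y'$ is smooth of dimension $v$ and $Y$ is reduced there. If
$j(\zeta^2u)$ vanished at $x_i$, then $j(\zeta^2u)/\zeta$ would be a regular
isotropic section. Its value at $x_i$ would lie in $(N_1\otimes\omega)^\perp$
and project to $\pm f_1$, which is not isotropic. So the point is good. This
completes the proof of proposition \ref{kernel}. \qed

\section{Proof of theorems \ref{main} and \ref{spin}}

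\subsection{Proof of proposition \ref{span}}

By proposition \ref{trace}, $H^0(\BB,L)$ embeds in the image of the
finite-dimensional space $H^0(Z,\omega_Z\otimes\cA\otimes\Phi_\delta(N[1]))$ in
$H^0(S,L)$. So it is finite-dimensional, and every linear form on it is of the
type $t\mapsto\sum c_it(E_i)$ with $E_i\in\BB^\circ$. If such a form kills all
the $\theta_F$, then propositions \ref{trace} and \ref{kernel}.2 give
$$\sum c_it(E_i)=\pm\,\mathrm{tr}_Z\Big(\sum c_i\sigma_{E_i}\Big)(\bar t)=0$$
for all $t$. Hence the $\theta_F$ span.

Now let $t\in H^i(\BB,L)$ with $i>0$. By proposition \ref{kernel}.1 and generic
flatness, the derived restriction $\GG|_Z$ is a sheaf. By Serre duality,
$\bar t$ lies in the dual of $H^{-i}(Z,\GG\otimes\cA^{-1})=0$. So $t|_S=0$. It
remains to make our choices so that $H^i(\BB,L)\ra H^i(S,L)$ is injective.

Choose $\BB^\circ$ with complement of codimension greater than $i$. For
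$n\leq2$ we can take $\BB$ itself. For $n\geq3$ this is possible because the
bundles of a given Harder--Narasimhan type have codimension at least
$\deg\mathfrak n+(g-1)\,\mathrm{rk}\,\mathfrak n$. Here $\mathfrak n$ is the
bundle of nilradicals of the self-dual Harder--Narasimhan flag, and
$\deg\mathfrak n$ is at least the largest slope. Next take $a$ so large that
$H$ surjects onto the fibres of $E_0\otimes V^\vee$ at $i+1$ given points. Then
the complement of $S$ in the vector bundle $H$ has codimension greater than
$i$. All the stacks are smooth, so each of the maps
$$H^i(\BB,L)\lra H^i(\BB^\circ,L)\lra H^i(H,L)\lra H^i(S,L)$$
is injective. Hence $t=0$. \qed

\subsection{Proof of theorem \ref{main}}

Take $F_*\in\BB'$. By lemma \ref{components}.1, a bundle $F$ as in proposition
\ref{span} lies in $\BB'$ or in one of the discarded components of rank $2$. In
the second case $h^0(E\otimes F)>0$ for all $E$, so $\theta_F=0$. Thus
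$H^0(\BB,L)$ is spanned by the $\theta_F$ with $F\in\BB'$, and $L$ has no
higher cohomology.

Since $E\otimes F=(F\otimes\kappa^{-1})\otimes(E\otimes\kappa)$, the same holds
with the two sides exchanged. So the map $H^0(\BB',L')^\vee\ra H^0(\BB,L)$ and
its transpose are both surjective. \qed

\subsection{Proof of theorem \ref{spin}}

The decomposition used here is that of \cite{BLS}. The map
$\MM^\pm(\Spin_n)\ra\MM^\pm(\SO_n)$ is a $\mu_2$-gerbe over a Galois cover with
group $JC[2]$. So the direct image of $\cO$ is a sum of $2^{2g}$ line bundles
with trivial square, and every line bundle which becomes trivial upstairs is
one of them.

For $\eta\in JC[2]$ put $\chi_\eta=L_{\kappa\eta}\otimes L_\kappa^{-1}$. Its
square is trivial by lemma \ref{seesaw}. The Picard group of
$\MM^\pm(\Spin_n)$ is torsion-free in every characteristic (\cite{BH} section
4), so $\chi_\eta$ becomes trivial upstairs. The $\chi_\eta$ are pairwise
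distinct on $\MM^\pm(\SO_n)$. Indeed, on the family
$\xi\oplus\xi^{-1}\oplus\cO^{n-2}$, with $\xi$ of degree $0$ or $1$, the
$L_{\kappa\eta}$ are distinct translates of a principal polarization. So the
direct image is $\bigoplus\chi_\eta$.

The map $\MM^\pm(\SO_n)\ra\BB^\pm$ is the double cover defined by $\lambda$,
and $\PP$ is the pull-back of $L_\kappa$. Hence
\begin{equation}\label{decomposition}
H^i(\MM^\pm(\Spin_n),\PP^k)=\bigoplus_{\eta\in JC[2]}\ \bigoplus_{j=0,1}
H^i(\BB^\pm,L_\kappa^k\otimes\chi_\eta\otimes\lambda^j).
\end{equation}
We have $L_\kappa^k\otimes\chi_\eta=L_F$ for
$F=\kappa^{\oplus(k-1)}\oplus\kappa\eta$. So by lemma \ref{components}.3, the
line bundles on the right are the $L_F$, one for each determinant and parity of
$F$. Each determinant and parity gives exactly one component $\BB'$, except for
odd $F$ of rank $2$ and determinant $\omega$. For those all $\theta_F$ vanish,
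so the summand is zero by proposition \ref{span}. The isomorphism and the
vanishing now follow from theorem \ref{main} and proposition \ref{span}.

Finally suppose $\mathrm{char}\,K=p>0$. Lift $C$ and $\kappa$ to the ring
$W(K)$ of Witt vectors. The stacks of orthogonal and $\omega$-orthogonal
bundles are smooth over $W(K)$, and determinant and parity are locally
constant. So $\BB^\pm$ lifts to a smooth stack $\tilde\BB$ with geometrically
connected fibres, and every $F$ lifts to some $\tilde F$. For a fixed
determinant and parity, the line bundles $L_{\tilde F}$ are isomorphic on the
generic fibre. They are then isomorphic on $\tilde\BB$, since the special fibre
is an irreducible principal divisor.

The module $\Omega=H^0(\tilde\BB,L_{\tilde F})$ is torsion-free and
$p$-adically separated, and $\Omega[1/p]$ is the finite-dimensional space of
sections on the generic fibre. So $\Omega$ is free of finite rank. The
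injection $\Omega/p\Omega\ra H^0(\BB^\pm,L_F)$ is surjective, because every
$\theta_F$ lifts. So each summand of \eqref{decomposition} has the same
dimension as in characteristic zero. \qed

\section{Final remarks}

{\bf 1.} Let $n,k\geq3$. The space $H^0(\MM(\SO_n),L_\kappa^k)$ is the sum of
the four spaces $H^0(\BB^\pm,L_\kappa^k\otimes\lambda^j)$, which correspond to
the four pairs of components with trivial determinant. So theorem \ref{main}
shows that $\theta(E\otimes E'\otimes\kappa)$ gives an isomorphism
$$H^0(\MM(\SO_k),L_\kappa^n)^\vee\map{\sim}H^0(\MM(\SO_n),L_\kappa^k)$$
for every theta-characteristic $\kappa$. For odd $n$ and $k$ this contradicts
the negative statement in the introduction of \cite{MW}, which is obtained by
sewing and explicit computations with conformal blocks. We have not located the
source of the discrepancy. Nothing from \cite{MW} is used above.

\bigskip
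\noindent
{\bf 2.} In genus $1$ the odd case can be tested by hand. Let $n=2\nu+1$ and
$k=2\rho+1$. A general bundle is a sum of line bundles of order at most $2$ and
of pairs $\xi\oplus\xi^{-1}$, and each pair is a point of
$JC/\pm1=\mathbb P^1$. Up to factors depending on one side only, $\theta$ is
the resultant of the two resulting sets of points. For $E\in\BB^+$, the pairing
thus has rank $\binom{\nu+\rho}{\nu}$ for each of the three even $\kappa$, and
rank $\binom{\nu+\rho-1}{\nu}$ for the odd one. The total
$3\binom{\nu+\rho}{\nu}+\binom{\nu+\rho-1}{\nu}$ is the number of weights of
level $k$ of $\Spin_n$, in agreement with theorem \ref{spin}.

\bigskip
\noindent
{\bf 3.} The case $n=k=1$ has to be excluded. If $\kappa$ is even and
$h^0(\kappa)>0$, the components of $E=\cO$ and $F=\kappa$ each carry a
one-dimensional space of sections, but $\theta=0$. In the proof, the hypothesis
$(n,k)\neq(1,1)$ is used only in the case $k=1$ of proposition \ref{kernel}.2.

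\bigskip
\noindent
{\bf 4.} We do not treat characteristic $2$. There $JC[2]$ is not reduced when
$g>0$, so the decomposition \eqref{decomposition} is not available, and already
the statement of \cite{PR} would have to be reformulated.

\begin{thebibliography}{999999}

\bibitem[A]{A} T. Abe: Strange duality for parabolic symplectic bundles on a
pointed projective line, Int. Math. Res. Not. (2008), Art. ID rnn121

\bibitem[ABHS]{ABHS} O. Aharony, F. Benini, P.-S. Hsin, N. Seiberg:
Chern-Simons-matter dualities with SO and USp gauge groups, J. High Energy
Phys. (2017), no. 2, 072

\bibitem[B]{B} A. Beauville: Orthogonal bundles on curves and theta functions,
Ann. Inst. Fourier 56 (2006), 1405-1418

\bibitem[BLS]{BLS} A. Beauville, Y. Laszlo, C. Sorger: The Picard group of the
moduli of $G$-bundles on a curve, Compositio Math. 112 (1998), 183-216

\bibitem[BD]{BD} A. Beilinson, V. Drinfeld: Quantization of Hitchin's
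integrable system and Hecke eigensheaves, preprint

\bibitem[Be1]{Be1} P. Belkale: The strange duality conjecture for generic
curves, J. Amer. Math. Soc. 21 (2008), 235-258

\bibitem[Be2]{Be2} P. Belkale: Orthogonal bundles, theta characteristics and
symplectic strange duality, in Compact moduli spaces and vector bundles,
Contemp. Math. 564 (2012)

\bibitem[BH]{BH} I. Biswas, N. Hoffmann: The line bundles on moduli stacks of
principal bundles on a curve, Doc. Math. 15 (2010), 35-72

\bibitem[DP]{DP} A. Dold, D. Puppe: Homologie nicht-additiver Funktoren.
Anwendungen, Ann. Inst. Fourier 11 (1961), 201-312

\bibitem[HL]{HL} D. Halpern-Leistner: The derived category of a GIT quotient,
J. Amer. Math. Soc. 28 (2015), 871-912

\bibitem[H]{H} R. Hartshorne: Residues and duality, Lecture Notes in Math. 20,
Springer 1966

\bibitem[I]{I} L. Illusie: Complexe cotangent et d\'eformations I, Lecture
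Notes in Math. 239, Springer 1971

\bibitem[KR]{KR} A. Khan, D. Rydh: Virtual Cartier divisors and blow-ups,
arXiv:1802.05702

\bibitem[LS]{LS} Y. Laszlo, C. Sorger: The line bundles on the moduli of
parabolic $G$-bundles over curves and their sections, Ann. Sci. Ec. Norm. Sup.
30 (1997), 499-525

\bibitem[MO]{MO} A. Marian, D. Oprea: The level-rank duality for non-abelian
theta functions, Invent. Math. 168 (2007), 225-247

\bibitem[Mu]{Mu} S. Mukhopadhyay: Rank-level duality of conformal blocks for
odd orthogonal Lie algebras in genus $0$, Trans. Amer. Math. Soc. 368 (2016),
6741-6778

\bibitem[MW]{MW} S. Mukhopadhyay, R. Wentworth: Generalized theta functions,
strange duality, and odd orthogonal bundles on curves, Comm. Math. Phys. 370
(2019), arXiv:1608.04990

\bibitem[M]{M} D. Mumford: Theta characteristics of an algebraic curve, Ann.
Sci. Ec. Norm. Sup. 4 (1971), 181-192

\bibitem[O]{O} W.M. Oxbury: Spin Verlinde spaces and Prym theta functions,
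Proc. London Math. Soc. (3) 78 (1999), 52-76

\bibitem[OW]{OW} W.M. Oxbury, S.M.J. Wilson: Reciprocity laws in the Verlinde
formulae for the classical groups, Trans. Amer. Math. Soc. 348 (1996),
2689-2710

\bibitem[PR]{PR} C. Pauly, S. Ramanan: A duality for Spin Verlinde spaces and
Prym theta functions, J. London Math. Soc. (2) 63 (2001), arXiv:math/9912102

\bibitem[T]{T} C. Teleman: The quantization conjecture revisited, Ann. of Math.
152 (2000), 1-43

\end{thebibliography}

\end{document}
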